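# The defocusing MKdV equation on a half-line with arbitrary initial data

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Inverse scattering handles a mixed problem as effectively as the Cauchy problem when the boundary conditions are compatible with the Lax pair. Habibullin [1] showed that this happens for

$$u_t=u_{xxx}+6\varepsilon u^2u_x,\qquad x\ge0,\ t>0,\tag{1}$$
$$u(0,t)=u_x(0,t)=0,\tag{2}$$
$$u(x,0)=u_0(x).\tag{3}$$

He reduced (1)–(3) to a Riemann problem on six rays. His data are smooth, rapidly decreasing and consistent with (2) at the corner. For $\varepsilon=+1$ they must also satisfy spectral conditions.

In this paper $\varepsilon=-1$. We remove the assumptions of decay, smoothness and consistency, prove uniqueness with no condition at infinity, and describe all solutions of (1), (2). The focusing case is not treated.

A *solution* is a real function $u$ on $[0,\infty)\times(0,T)$, $T\le\infty$, that satisfies (1), (2) and has $u,u_x,u_{xx},u_{xxx},u_t$ continuous. Nothing is assumed as $x\to\infty$ or $t\to0$. For $k$ in $\Pi=\{\operatorname{Re}k>0\}$, the system

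$$\varphi_x=u\varphi+k\psi,\qquad \psi_x=k\varphi-u\psi\tag{4}$$

has, up to a factor, one solution in $L^2(0,\infty)$. The *Weyl function* of $u(\cdot,t)$ is $Z(k,t)=-\varphi(0)/\psi(0)$. It belongs to the class $\mathcal P$ of holomorphic maps $\Pi\to\Pi$ that are real on the positive axis. Let $\mathcal P_1=\{Z\in\mathcal P:Z(1)=1\}$. This set is compact under locally uniform convergence.

**Theorem 1.**

(a) Every solution has an initial trace
$$Z_0(k)=\lim_{t\to0}Z(k,t)/Z(1,t),\qquad Z_0\in\mathcal P_1,$$
and is determined by it.

(b) Every $Z_0\in\mathcal P_1$ is the trace of a solution with $T=\infty$. This solution is $C^\infty$ on $[0,\infty)\times(0,\infty)$ and extends meromorphically to $x\in\mathbb C$.

(c) The map $Z_0\mapsto u$ is a homeomorphism of $\mathcal P_1$ onto the set of global solutions, with the topology of $C^\infty$ convergence on compact sets.

Let $\mathcal X$ be the set of distributions $u_0=p'$ on $(0,\infty)$ with $p$ real and $e^{2|p|}\in L^1_{loc}[0,\infty)$. Convergence in $\mathcal X$ means that $e^{\pm2p_n}\to e^{\pm2p}$ in $L^1_{loc}[0,\infty)$ for some choice of primitives. This class contains $L^1_{loc}[0,\infty)$, all locally finite measures, and restrictions of elements of the scaling-critical space $H^{-1/2}_{loc}(\mathbb R)$.

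**Theorem 2.** For each $u_0\in\mathcal X$ there is exactly one solution with $u(\cdot,t)\to u_0$ in $\mathcal X$ as $t\to0$. It is global, and $(u_0,t)\mapsto u(\cdot,t)$ is continuous from $\mathcal X\times[0,\infty)$ to $\mathcal X$. The same holds with $L^2_{loc}[0,\infty)$ in place of $\mathcal X$.

**Theorem 3.**

(a) With an absolute constant $C$, every solution satisfies
$$|u_{xx}(0,t)|\le\frac1{\sqrt3\,\pi t},\qquad \int_0^Lu(x,t)^2\,dx\le\frac{(L+Ct^{1/3})^2}{12\,t}.$$
The number $12$ cannot be increased.

(b) For a global solution, $t^{1/3}u(t^{1/3}y,t)$ converges for all $y\ge0$ as $t\to\infty$ if and only if $Z_0(\delta k)/Z_0(\delta)\to k^\beta$ as $\delta\to0$ for some $\beta\in[-1,1]$. The limit is then the solution of the Painlevé II problem
$$w''=2w^3-\tfrac13yw+\tfrac\beta6,\qquad w(0)=w'(0)=0.$$

The Riemann problem approach to MKdV on a half-line was developed further, for decaying data, in [2, 3]. The linear-fractional evolution of Weyl functions goes back to L. A. Sakhnovich. A. L. Sakhnovich developed it under boundedness assumptions on the solution [4] and applied it to KdV in a quarter-plane [5]. The closest work to our construction is Ignatyev's [6]. He obtains solutions of integrable KdV boundary problems, in Marchenko's class, by identifying the Weyl functions of the $x$- and $t$-equations after a polynomial change of spectral parameter. Section 7 uses the same idea.

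On the whole line, MKdV is well posed in $H^s$ for $s>-1/2$ [7], and particular classes of non-decaying data are treated in [8, 9]. For KdV with non-decaying data see [10, 11]; in particular, Rybkin [10] constructs solutions that are nearly arbitrary at one infinity. We know of no earlier existence or uniqueness theorem for (1)–(3) without a restriction at infinity. Theorem 1 is an analogue of Widder's theorem on positive temperatures [12], with no sign condition on $u$.

Section 2 treats the linear problem and Section 3 gives the Lax pair. Sections 4 and 5 contain the direct and inverse spectral problems. In Section 6 we find the time dynamics of the Weyl function and recover solutions from it. Theorems 1, 2 and 3 are proved in Sections 7, 8 and 9.

Throughout, $g(t)=u_{xx}(0,t)$ and $\nu=4k^3$.

## 2. The mixed problem in the linear case

For a decaying solution of $u_t=u_{xxx}$ with conditions (2), the function $r(k,t)=-\int_0^\infty e^{-2kx}u\,dx$ satisfies $r_t=2\nu r+g$. The unknown real function $g$ drops out of

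$$D(\mu)=\operatorname{Im}r\big((\mu/4)^{1/3}e^{i\pi/3}\big),\qquad\mu>0,\tag{5}$$

and $D_t=-2\mu D$. This is the cancellation of [1, §2], read on a single ray. Two formulas recover $u$ from $D$, and both are needed later.

First, let $r$ be bounded and holomorphic in $\Pi$ and real on the positive axis, with $D$ integrable. Then, for a real constant $c$,

$$r(k)=c-\frac1\pi\int_0^\infty\frac{D(\mu)\,d\mu}{\mu+\nu},\qquad k>0.\tag{6}$$

Indeed, in the half-plane $\operatorname{Im}\nu>0$ the imaginary parts of the two sides are bounded harmonic functions with the same boundary values.

Second, put
$$S(\mu,s)=\sum_{n\ge0}\frac{(-2\mu)^ns^{3n+2}}{(3n+2)!}.$$
Then $S_{sss}=-2\mu S$ and $|S|\le|s|^2\exp((2\mu)^{1/3}|s|)$ for complex $s$. Integration by parts gives

$$\int_0^Le^{-2ks}S\,ds=\frac{1-e^{-2kL}\,(S_{ss}+2kS_s+4k^2S)|_{s=L}}{2(\mu+\nu)}.\tag{7}$$

Hence the linear solution is $u=\frac2\pi\int_0^\infty D(\mu,0)e^{-2\mu t}S(\mu,x)\,d\mu$.

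The linear problem does need a condition at infinity. With $\gamma(t)=e^{-1/t}$, the Tychonoff series $\sum\gamma^{(n)}(t)x^{3n+2}/(3n+2)!$ is a nonzero smooth solution with zero data. So the uniqueness in Theorems 1 and 2 is a nonlinear effect.

## 3. Lax representation on the half-line

For $Y=(\varphi,\psi)^T$ consider

$$Y_x=UY,\quad Y_t=VY,\qquad U=\begin{pmatrix}u&k\\k&-u\end{pmatrix},\quad V=\begin{pmatrix}v&v_+\\v_-&-v\end{pmatrix},\tag{8}$$

where $v=4k^2u+u_{xx}-2u^3$ and $v_\pm=4k^3-2k(u^2\pm u_x)$. This is the pair of [1] with $k=-i\xi$, written in another basis. For any $u$,

$$U_t-V_x+[U,V]=E\,\mathrm{diag}(1,-1),\qquad E=u_t-u_{xxx}+6u^2u_x.$$

At $x=0$, conditions (2) turn the second equation in (8) into

$$\varphi_t=g\varphi+\nu\psi,\qquad\psi_t=\nu\varphi-g\psi.\tag{9}$$

This is (4) with $(x,u,k)$ replaced by $(t,g,\nu)$.

In the variables $A=\varphi+\psi$, $B=\varphi-\psi$, system (4) reads

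$$A_x=kA+uB,\qquad B_x=uA-kB.\tag{10}$$

For $\rho=A/B$ the two equations (8) become

$$\rho_x=2k\rho+u(1-\rho^2)\tag{11}$$

and $\rho_t=R(\rho)$, where $R(\rho)=(8k^3-4ku^2)\rho+v(1-\rho^2)+2ku_x(1+\rho^2)$. By the zero curvature identity above, if $\rho$ satisfies (11), then $\Delta=\rho_t-R(\rho)$ satisfies

$$\Delta_x=(2k-2u\rho)\Delta+E(1-\rho^2).\tag{12}$$

## 4. The direct problem on a half-line

Every $Z\in\mathcal P$ has the Herglotz representation
$$Z(k)=\int_{[0,\infty]}\frac{k(1+\lambda^2)}{k^2+\lambda^2}\,d\sigma(\lambda),\qquad\sigma\ge0,$$
and $\mathcal P_1$ corresponds to probability measures. It follows that

$$|\arg Z(k)|\le|\arg k|\quad(k\in\Pi),\qquad \Big|\log\frac{Z(k)}{Z(k')}\Big|\le\Big|\log\frac k{k'}\Big|\quad(k,k'>0).\tag{13}$$

If $u=p'$, the substitution $\varphi=e^p\Phi$, $\psi=e^{-p}\Psi$ brings (4) to the form

$$\Phi'=kh_-\Psi,\qquad\Psi'=kh_+\Phi,\tag{14}$$

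with $h_\pm=e^{\pm2p}$. More generally, let $h_\pm\ge0$ be locally integrable on $[0,\infty)$, neither identically zero, with $h_++h_->0$ and $\int_0^\infty(h_++h_-)=\infty$. Then (14) is a limit point canonical system for $(\Phi,-i\Psi)$ with spectral parameter $ik$. We have

$$(\operatorname{Re}\Phi\bar\Psi)'=\operatorname{Re}k\,\big(h_+|\Phi|^2+h_-|\Psi|^2\big).\tag{15}$$

The *Weyl solution* is the one, unique up to a factor, for which the right side is integrable. Equivalently, $\operatorname{Re}\Phi\bar\Psi\le0$ for all $x$. The Weyl function is $-\Phi(0)/\Psi(0)\in\mathcal P$.

We use de Branges' theorem in the following form; see [13, §2.1]. The Hamiltonians are diagonal because functions in $\mathcal P$ are real on the real axis.

**(B1)** Each function in $\mathcal P$ is the Weyl function of a system (14). The system is unique up to a change of the independent variable.

**(B2)** Normalize the variable so that $h_++h_-=1$. Then locally uniform convergence of the Weyl functions is equivalent to locally uniform convergence of the primitives of $h_\pm$.

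Write $z_p$ for the Weyl function when $h_\pm=e^{\pm2p}$. The condition $h_+h_-=1$ fixes the variable, so $z_p$ determines $p$. Also $z_{p+c}=e^{-2c}z_p$, and $z_p$ is continuous under $L^1_{loc}$ convergence of $e^{\pm2p}$. Thus each $u_0\in\mathcal X$ has one *normalized primitive*, for which $z_p\in\mathcal P_1$, and convergence in $\mathcal X$ can be tested on these primitives. For continuous $u$, the Weyl function $Z$ is $z_p$ with $p(0)=0$, and it determines $u$.

We call $r=(Z-1)/(Z+1)$ the *Weyl coefficient*. On the Weyl solution, $|\rho|<1$ and $\rho|_{x=0}=r$. For smooth $u$, equation (11) has a unique formal solution $\sum_{n\ge1}\rho_nk^{-n}$. Its coefficients are polynomials without constant term in $u$ and its derivatives.

**Proposition 1.** For smooth $u$, $r(k)\sim\sum\rho_n(0)k^{-n}$ as $k\to+\infty$. If $u$ has compact support, the expansion is uniform in $\Pi$.

*Proof.* Let $\rho^N$ be a partial sum and $d=\rho-\rho^N$. Then
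$$d_x=\big(2k-u(\rho+\rho^N)\big)d+O(|k|^{-N}).$$
Solve this backwards from $x=1$, where $|d|\le2$ for large $k$. In the second case, start from a point beyond the support, where $d=0$. ∎

## 5. The inverse problem

The next statement is a version of Krein's method; compare [14]. We prove it because we need the dependence on parameters. Write $\hat f(k)=\int e^{-2ks}f(s)\,ds$ and $F_L=F\cdot1_{[0,L]}$.

**Proposition 2.** Let $r$ be holomorphic in $\Pi$ with $|r|<1$, and let $F\in C^1[0,\infty)$ be real. Suppose that for each $L$

$$r(k)+\hat F_L(k)=O(e^{-2kL}),\qquad k\to+\infty.\tag{16}$$

Put $(\Gamma f)(s)=\int_0^{x-s}F(x-s-s')f(s')\,ds'$. Then for each $x>0$ the system

$$a=\Gamma b,\qquad b=F(x-\cdot)+\Gamma a\tag{17}$$

has a unique solution $a(s;x),b(s;x)$, $0\le s\le x$. The function $u(x)=b(0;x)$ is continuous and has Weyl coefficient $r$.

*Proof.* By the Phragmén–Lindelöf principle, a bounded holomorphic function in $\Pi$ that is $O(e^{-2kL})$ on the positive axis belongs to $e^{-2kL}H^\infty(\Pi)$. If this holds for every $L$, the function vanishes. In particular, (16) determines $F$.

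Let $C_x$ be convolution with $F$ on $L^2(0,x)$. By (16) and the principle just stated, $C_x$ is a compression of multiplication by $-r$ on $H^2(\Pi)$. Hence $\|C_x\|\le1$, and $C_x$ is compact.

Suppose $\|C_xf\|=\|f\|\ne0$. Then all translates $f(\cdot-h)$, $0\le h\le1$, lie in the finite-dimensional kernel of $1-C_{x+1}^*C_{x+1}$. This is impossible, since they are linearly independent. So $\|C_x\|<1$. As $(\Gamma f)(s)=(C_xf)(x-s)$, system (17) is uniquely solvable.

The substitution $s=x\sigma$ turns (17) into a Fredholm system in $C[0,1]$ that is $C^1$ in $x$. Therefore $a,b$ are $C^1$ in $(s,x)$. Differentiating (17) gives
$$a_x=uF(x-\cdot)+\Gamma(b_x+b_s),\qquad b_x+b_s=\Gamma a_x.$$
So the pair $(a_x-ub,\ b_x+b_s-ua)$ solves the homogeneous system and vanishes. Since $a(x;x)=0$, it follows that
$$\alpha=e^{kx}(1+\hat a),\qquad\beta=e^{kx}\hat b$$
solve (10) with initial value $(1,0)$. The solution with initial value $(0,1)$ is $(\beta(x,-k),\alpha(x,-k))$.

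The second equation in (17) says that $b(x-s)=F(s)+(F*a)(s)$ on $[0,x]$. With (16), this gives
$$r\alpha(x,k)+\beta(x,-k)=O(e^{-kx}),\qquad k\to+\infty.$$
Let $r_u$ be the Weyl coefficient of $u$, and let $(A,B)$ be the Weyl solution starting from $(r_u,1)$. Then $\alpha B-\beta A=1$ and $|A|<|B|$, so $|A|(|\alpha|-|\beta|)\le1$. Hence
$$r_u\alpha(x,k)+\beta(x,-k)=A=O(e^{-kx})$$
as well. Thus $r-r_u=O(e^{-2kx})$ for every $x$, and $r=r_u$. ∎

**Remark to Proposition 2.** The system in $C[0,1]$ also gives the following.

- The potential $u$ depends continuously on $F$ under locally uniform convergence. It depends smoothly on $x$ and on parameters when $F$ does.
- If $F$ is entire, the analytic Fredholm theorem makes $u$ meromorphic, with no poles on $[0,\infty)$.
- If $F=O(s^2)$, then $b=O(x^2)$, $a=O(x^5)$, and $u(x)=F(x)+O(x^8)$.

## 6. Time dynamics and boundary conditions

**Proposition 3.** The Weyl function of any solution satisfies

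$$Z_t=2gZ+\nu(Z^2-1),\qquad\text{equivalently}\qquad r_t=2\nu r+g(1-r^2).\tag{18}$$

*Proof.* Fix $k>0$ and $t_0\in(0,T)$. Let $Y_1,Y_2$ solve both equations (8), with values $(1,1)$ and $(0,1)$ at $(0,t_0)$. Their Wronskian is $1$. On an interval $I$ around $t_0$, the functions $\varphi_1,\psi_1$ are positive at $x=0$. By (4) they are then positive for all $x\ge0$. Put $f=\varphi_2/\varphi_1$ and $\tilde f=\psi_2/\psi_1$. Then
$$f_x=\frac k{\varphi_1^2}>0,\qquad\tilde f_x=-\frac k{\psi_1^2}<0,\qquad\tilde f-f=\frac1{\varphi_1\psi_1},\qquad(\varphi_1\psi_1)_x\ge2k\varphi_1\psi_1 .$$

So $f$ increases and $\tilde f$ decreases to a common limit $c(t)$ as $x\to\infty$. Both lie between $f(0,t)$ and $\tilde f(0,t)$, so they are bounded, locally uniformly in $t$. The components of $Y_2-c(t)Y_1$ have opposite signs, so this is the Weyl solution at time $t$.

We show that $c$ is constant. From (8), $f_t=v_+/\varphi_1^2$ and $\varphi_{1,xx}=(k^2+u^2+u_x)\varphi_1$. These give the Schwarzian KdV equation
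$$f_t-f_{xxx}-6k^2f_x=-6(\varphi_{1,x}/\varphi_1)^2f_x\le0.$$
In the same way,
$$\tilde f_t-\tilde f_{xxx}-6k^2\tilde f_x=-6(\psi_{1,x}/\psi_1)^2\tilde f_x\ge0.$$

Take $\eta\in C_c^\infty(1,2)$ with $\eta\ge0$ and $\int\eta=1$. Multiply both inequalities by $L^{-1}\eta(x/L)$ and integrate over $x$ and over $[t_1,t_2]\subset I$. Since $f,\tilde f$ are bounded, integration by parts shows that the terms with $x$-derivatives are $O(1/L)$. As $L\to\infty$, the first inequality gives $c(t_2)\le c(t_1)$ and the second gives $c(t_2)\ge c(t_1)$.

Thus the Weyl solution satisfies (9) at $x=0$, which is (18) for $k>0$. The transfer matrix of (9) is entire in $k$, so the resulting linear-fractional relation between $Z(k,t_1)$ and $Z(k,t_2)$ extends to $\Pi$. ∎

Call $(g,Z)$ a *Weyl family* on $(0,T)$ if $g$ is real and continuous, $Z(\cdot,t)\in\mathcal P$, and (18) holds for all $k\in\Pi$. Define $D(\mu,t)$ from $r(\cdot,t)$ by (5).

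**Proposition 4.** Every Weyl family satisfies, for $k>0$,

$$|D|\le\frac{e^{-2\mu t}}{\sqrt3},\qquad r=-\frac1\pi\int_0^\infty\frac{D\,d\mu}{\mu+\nu},\qquad g=\frac2\pi\int_0^\infty D\,d\mu,\tag{19}$$

$$Z(k,t)^{\pm1}\le2\max\big\{k(4t)^{1/3},\ k^{-1}(4t)^{-1/3}\big\}.\tag{20}$$

On compact subintervals of $(0,T)$,
$$|g^{(n)}|\le C_n,\qquad|\partial_t^nD|\le C_n(1+\mu)^ne^{-2\mu t},$$
with constants independent of the family. The Weyl families on $(0,\infty)$ form a compact set, with $g$ converging in $C^\infty_{loc}$ and $Z$ locally uniformly.

*Proof.* On the ray $\arg k=\pi/3$ we have $\nu=-\mu<0$. There $\theta=\arg Z$ satisfies $|\theta|\le\pi/3$ by (13), and (18) gives
$$\partial_t\tan\tfrac\theta2=-\mu\big(|Z|+|Z|^{-1}\big)\tan\tfrac\theta2 .$$
This equation does not contain $g$. Integrating from time $s$ and letting $s\to0$, we get $|\tan\frac\theta2|\le e^{-2\mu t}/\sqrt3$. Since
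$$|D|=\frac{2|Z||\sin\theta|}{1+|Z|^2+2|Z|\cos\theta}\le\big|\tan\tfrac\theta2\big|,$$
the first bound in (19) follows.

Now (6) holds with a continuous $c(t)$. Integrate the equation for $r$ over any $[t_1,t_2]$ and let $\nu\to+\infty$. The terms of order $\nu$ give $c=0$. The terms of order $1$ then give the formula for $g$.

At $\nu=1/t$, (19) gives $|r|\le1/(2\sqrt3\pi)<1/10$. So $\frac12\le Z\le2$ there, and (13) yields (20).

On the ray, $D_t=-2(\mu+g\operatorname{Re}r)D$. Suppose $g\in C^n$. By this equation and (18), $\partial_t^{n+1}D$ equals $D$ times a polynomial in $\mu,\operatorname{Re}r,\operatorname{Im}r,g,\dots,g^{(n)}$ of degree at most $n+1$ in $\mu$. By (19), $g\in C^{n+1}$. Induction gives the stated bounds.

Compactness follows from the Arzelà–Ascoli and Montel theorems. Limits remain in $\mathcal P$ by (20). ∎

**Proposition 5.** Every Weyl family comes from a solution, obtained from (17) with

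$$F(s,t)=\frac2\pi\int_0^\infty D(\mu,t)S(\mu,s)\,d\mu.\tag{21}$$

This solution is smooth, is meromorphic in $x$, and depends continuously in $C^\infty_{loc}$ on the family.

*Proof.* By Proposition 4, $F$ is entire in $s$ and smooth in $t$. By dominated convergence, it depends continuously on the family together with all its derivatives. Formulas (7) and (19) give (16). Proposition 2 and its remark now provide a function $u(x,t)$ with Weyl function $Z(\cdot,t)$ and with the stated regularity and continuity.

We have $F=\frac12g(t)s^2+O(s^5)$. So (2) holds and $u_{xx}(0,t)=g(t)$.

It remains to prove $E=0$. Let $\rho$ be the formal solution of (11), and consider the formal Laurent series $\Delta=\rho_t-R(\rho)=\sum\Delta_nk^{-n}$. By (12), $\Delta_n=0$ for $n\le0$, and for $n\ge0$
$$\Delta_{n+1}=-2^{-n-1}\partial_x^nE+\sum_{j<n}c_{nj}\,\partial_x^jE$$
with smooth coefficients $c_{nj}$.

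By Proposition 1, $\rho|_{x=0}$ is the asymptotic series of $r(k,t)$. By (19) and the bound on $D_t$, this series may be differentiated in $t$. Hence (18) says that $\Delta_n(0,t)=0$ for all $n$. So all $x$-derivatives of $E$ vanish at $x=0$. Since $E$ is analytic in $x$ on $[0,\infty)$, it vanishes identically. ∎

Propositions 3 and 5 put solutions in one-to-one correspondence with Weyl families.

## 7. On solvability for an arbitrary initial trace

Given a Weyl family, let $P$ be a primitive of $g$ and put $z=e^{-2P}Z$. By (18) and (20), for $k>0$ and $t\le1$,
$$\partial_t\log z=\nu\,(Z-Z^{-1})=O(t^{-1/3}).$$
Hence $z(k,t)$ has a positive limit $Z_0(k)$ as $t\to0$. Fix the constant in $P$ by requiring $Z_0(1)=1$. Then

$$|\log z(k,t)-\log Z_0(k)|\le C_kt^{2/3},\qquad e^{\pm2P(t)}\le Ct^{-1/3}\qquad(k>0,\ t\le1),\tag{22}$$

with constants independent of the family. By Vitali's theorem the convergence is locally uniform in $\Pi$, and $Z_0\in\mathcal P_1$. This is the trace of Theorem 1. By dominated convergence, $Z_0$ and $P(t)$ depend continuously on the family.

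**Proposition 6.** Each $Z_0\in\mathcal P_1$ is the trace of a Weyl family on $(0,\infty)$. Two Weyl families with the same trace coincide on their common interval.

*Proof. Uniqueness.* We have $z_t=\nu(e^{2P}z^2-e^{-2P})$. This is the equation for $-\Phi/\Psi$ in (14), with variable $t$, parameter $\nu$, and $h_\pm=e^{\pm2P}$. By (22), these coefficients are integrable at $t=0$.

Take $T'<T$. Continue the system beyond $T'$ by the one whose Weyl function is $\nu\mapsto z((\nu/4)^{1/3},T')$; it exists by (B1). The combined system has Weyl function $Z_0((\nu/4)^{1/3})$.

By (B1), two families with the same trace give the same system up to a change of variable. The change is the identity as long as both systems have $h_+h_-=1$. So the two functions $P$ agree. The two functions $z$ then agree too, because they solve the same equation with the same initial value.

*Existence.* First let $Z_*\in\mathcal P$ have Weyl coefficient satisfying $|r_*(k)|\le e^{-2\delta\operatorname{Re}k}$ for some $\delta>0$. The corresponding function $D_*$ decreases faster than any power of $\mu$. By (6),
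$$r_*=-\int_0^\infty e^{-2\nu\tau}G(\tau)\,d\tau,\qquad G(\tau)=\frac2\pi\int_0^\infty D_*(\mu)e^{-2\mu\tau}\,d\mu,$$
and $G$ is bounded and smooth on $[0,\infty)$. Apply Proposition 2 in the variables $(t,\nu)$. It gives a continuous $g$ on $[0,\infty)$ for which (9) has Weyl function $Z_*((\nu/4)^{1/3})$.

For $k\in\Pi$, solve (9) with initial value $(-Z_*(k),1)$. Then $\operatorname{Re}\varphi\bar\psi<0$ for all $t\ge0$:

- If $|\arg k|<\pi/6$, this holds because $(\varphi,\psi)$ is the Weyl solution of (9).
- If $\pi/6\le|\arg k|<\pi/2$, then $\operatorname{Re}\nu\le0$. By (15), $\operatorname{Re}\varphi\bar\psi$ is nonincreasing, and it starts negative.

Thus $Z=-\varphi/\psi$ defines a Weyl family with $Z(k,0)=Z_*(k)$.

For a general $Z_0$ with Weyl coefficient $r_0$, apply this to $r_*=e^{-2\delta k}r_0$ and let $\delta\to0$. By Proposition 4 a subsequence of the families converges. Its limit has trace $Z_0$, since the trace is continuous. ∎

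**Proof of Theorem 1.** Parts (a) and (b) follow from Propositions 3, 5 and 6. The trace is a continuous bijection from the compact set of Weyl families on $(0,\infty)$ onto $\mathcal P_1$, so its inverse is continuous. By Proposition 5, $Z_0\mapsto u$ is a continuous bijection with compact domain. This gives (c). ∎

## 8. The initial condition

Let $u_0\in\mathcal X$ have normalized primitive $p_0$. Any solution tending to $u_0$ in $\mathcal X$ has trace $z_{p_0}$. Convergence in $L^2_{loc}$ implies convergence in $\mathcal X$. So uniqueness in Theorem 2 follows from Theorem 1.

Let $u$ now be the solution with trace $z_{p_0}$, and put
$$p(x,t)=P(t)+\int_0^xu(y,t)\,dy.$$
Then $z_{p(\cdot,t)}=z(\cdot,t)$ and $p_t=u_{xx}-2u^3$. We must show that $u$ attains its data.

**Smooth data.** Let $u_0\in C_c^\infty(0,\infty)$ vanish on $[0,\delta]$. By (11), its Weyl coefficient obeys $|r_*|\le e^{-2\delta\operatorname{Re}k}$. By the proof of Proposition 6, $g$ is continuous on $[0,\infty)$ and $r(k,0)=r_*(k)$. By Proposition 1, $r_*=O(|k|^{-3})$ in $\Pi$.

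For $k=1+iy$ with $|y|\ge1$ we have $\operatorname{Re}\nu\le-8y^2$. Variation of constants in (18) gives $|r(k,t)|\le|r_*(k)|+Cy^{-2}$ for $0\le t\le1$. Since (16) determines $F$,
$$F(s,t)=-\frac1\pi\int_{\mathbb R}r(1+iy,t)e^{2(1+iy)s}\,dy .$$
By dominated convergence, $F(\cdot,t)$ tends locally uniformly as $t\to0$ to the $C^1$ function associated with $r_*$. By Proposition 2 and its remark, $u(\cdot,t)\to u_0$ locally uniformly. Hence also $p(\cdot,t)\to p_0$.

**Two inequalities.** Put $m=e^{\pm2p}$. Direct calculation gives $m_t=(m_{xx}-6u^2m)_x$, with $m_x=m_{xx}=0$ at $x=0$. Writing $y=L-x$ and integrating by parts, we find
$$\frac d{dt}\int_0^Ly^4m\,dx=12L^2m(0,t)-24\int_0^Ly\,(1\mp yu)^2m\,dx .$$
With (22), this gives for smooth data and $t\le1$

$$\int_0^L(L-x)^4e^{\pm2p(x,t)}dx\le\int_0^L(L-x)^4e^{\pm2p_0}dx+CL^2t^{2/3}.\tag{23}$$

The second inequality comes from Kato's identity [15],
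$$(u^2)_t=\big((u^2)_{xx}-3u_x^2-3u^4\big)_x.$$
We absorb the lower order terms into $u^4$, in the manner of [16]. Fix a nonincreasing $\chi\in C^3$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and has $K^2=\int_0^1\chi'''^2/|\chi'|<\infty$. Let $W=\chi((x-x_0-ct)/\ell)$ with $c\ge0$. The boundary terms vanish by (2), so

$$\frac d{dt}\int_0^\infty Wu^2dx\le\int_0^\infty\Big[\big(c|W_x|+|W_{xxx}|\big)u^2-3|W_x|u^4\Big]dx\le\frac{(c+K\ell^{-2})^2}{12}.\tag{24}$$

The last step maximizes over $u^2$ and uses Minkowski's inequality. Taking $c=0$ and $x_0=L$, we obtain for smooth data

$$\int_0^Lu(x,t)^2dx\le\int_0^{L+\ell}u_0^2\,dx+K^2t\,\ell^{-4}.\tag{25}$$

The space $C_c^\infty(0,\infty)$ is dense in $L^2_{loc}$. It is also dense in $\mathcal X$: truncate $p_0$, then approximate boundedly and almost everywhere. By Theorem 1(c) and the continuity of $P(t)$, inequality (23) extends to all $u_0\in\mathcal X$, and (25) to all $u_0\in L^2_{loc}$.

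**Proof of Theorem 2.** Continuity at times $t>0$ follows from Theorem 1(c). Let $u_0^n\to u_0$ in $\mathcal X$ and $t_n\downarrow0$. Let $p_n$ be the function $p(\cdot,t_n)$ for the datum $u_0^n$. It remains to show $e^{\pm2p_n}\to e^{\pm2p_0}$ in $L^1_{loc}$. For a constant sequence of data, this is attainment of the initial condition.

By (22), $z_{p_n}\to z_{p_0}$. For $n\ge0$ put $\tau_n(x)=\int_0^x(e^{2p_n}+e^{-2p_n})$. Let $h_n$ be $e^{2p_n}/(e^{2p_n}+e^{-2p_n})$, regarded as a function of $\tau=\tau_n(x)$. By (B2), $h_n\to h_0$ weak-$*$ in $L^\infty$.

The inverse function of $\tau_n$ is $\int_0^\tau\sqrt{h_n(1-h_n)}$. The integrand is concave in $h_n$, so this integral is weakly upper semicontinuous. Therefore $\liminf\tau_n(x)\ge\tau_0(x)$ for every $x$. On the other hand, (23) gives
$$\limsup_n\int_0^L(L-x)^3\tau_n\,dx\le\int_0^L(L-x)^3\tau_0\,dx .$$
So $\tau_n\to\tau_0$ in $L^1_{loc}$, and by monotonicity also pointwise. Consequently $\int_Je^{\pm2p_n}\to\int_Je^{\pm2p_0}$ for every bounded interval $J$.

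Given $\delta>0$, choose a step function $q$ with
$$\int_0^L\big(\cosh2(p_0-q)-1\big)dx<\delta .$$
The same inequality then holds for $p_n$ when $n$ is large. Since $\cosh2y-1\ge2y^2$, we get $p_n\to p_0$ in $L^2_{loc}$. Scheffé's lemma now gives $e^{\pm2p_n}\to e^{\pm2p_0}$ in $L^1_{loc}$.

If $u_0^n\to u_0$ in $L^2_{loc}$, we already know that $u^n(\cdot,t_n)\to u_0$ as distributions. By (25), letting $\ell\to0$ after $n\to\infty$,
$$\limsup\|u^n(\cdot,t_n)\|_{L^2(0,L)}\le\|u_0\|_{L^2(0,L)}.$$
So the convergence is strong. ∎

## 9. Universal bounds and large times

**Proof of Theorem 3.** The bound on $g$ follows from (19).

For the second bound, integrate (24) from $s$ to $t$ with $c=(L+\ell)/(t-s)$ and $x_0=-\ell-cs$. The weight vanishes on $x\ge0$ at time $s$ and equals $1$ on $[0,L]$ at time $t$. Let $s\to0$ and take $\ell=t^{1/3}$. This gives the bound with $C=1+K$.

For (b), put $u_\lambda(x,t)=\lambda u(\lambda x,\lambda^3t)$. This solution has Weyl function $Z(k/\lambda,\lambda^3t)$ and trace $Z_0(k/\lambda)/Z_0(1/\lambda)$. Since
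$$u_\lambda(x,t)=t^{-1/3}u_{\lambda t^{1/3}}(xt^{-1/3},1),$$
the limit in (b) exists exactly when $u_\lambda$ converges pointwise as $\lambda\to\infty$. By Theorem 1(c), this is equivalent to convergence of the traces, and the convergence then holds in $C^\infty_{loc}$. A limiting trace is multiplicative in $k>0$, so it equals $k^\beta$. By (13), $|\beta|\le1$.

By uniqueness, the solution with trace $k^\beta$ is invariant under scaling. So it equals $t^{-1/3}w(xt^{-1/3})$, where
$$w''=2w^3-\tfrac13yw+\gamma,\qquad w(0)=w'(0)=0,\qquad g=\gamma/t.$$
Here $e^{2P}$ is a multiple of $t^{2\gamma}$ and $Z(k,t)=Z(1,k^3t)$. Hence $z(k,t)=k^{6\gamma}z(1,k^3t)$, and letting $t\to0$ gives $\beta=6\gamma$.

For $\beta=1$ the profile solves $w'=y/6-w^2$ with $w(0)=0$. Thus $0\le w\le\sqrt{y/6}$ and
$$\int_0^Lw^2dy=\frac{L^2}{12}-w(L)=\frac{L^2}{12}+O(\sqrt L).$$
So the number $12$ is optimal. ∎

The same solution has $tg=1/6$, while $1/(\sqrt3\pi)<0.184$. We do not know the best constant in the first bound. It attracts, for example, the solution with $u_0\equiv1$, whose Weyl function is $k/(1+\sqrt{1+k^2})$. Shifting the time origin in Theorem 3(a) shows that a solution defined for all $t\in(-\infty,T)$ vanishes.

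Theorem 3(a) fails for $\varepsilon=+1$. In that case an energy estimate shows that $w''=-2w^3-\frac13yw+\gamma$, $w(0)=w'(0)=0$, is solvable on $[0,\infty)$ for every $\gamma$. So $t\,u_{xx}(0,t)$ can take any value.
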